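\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\ratmap}{\dashrightarrow}

\title[Grinenko's conjecture in degree 3]{Grinenko's conjecture for del Pezzo fibrations of degree $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

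\begin{document}

\begin{abstract}
Grinenko conjectured that a del Pezzo fibration of degree at most $3$ over $\mbP^1$ is birationally rigid exactly when it satisfies the $K$-condition.
We give nonsingular counterexamples of degree $3$.
We then decide birational rigidity for every nonsingular cubic fibration whose fibers have at most one node.
For these the conjecture holds outside two explicit loci in a single deformation family.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A del Pezzo fibration is a complex $3$-dimensional Mori fiber space $\pi \colon X \to \mbP^1$.
We denote a fiber by $F$ and set $H = -K_X$.
We call $X/\mbP^1$ {\it birationally rigid} if every birational map from $X$ to a Mori fiber space takes a general fiber of $\pi$ to a fiber.
It satisfies the {\it $K$-condition} if $H$ is not in the interior of the mobile cone, that is, if no mobile $\mbQ$-linear system has class $H - \varepsilon F$ with $\varepsilon > 0$.
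The following criterion has guided the study of these varieties.

\begin{Conj}[{\cite[Conjecture 1.5]{Gri99}, \cite[Conjecture 1.6]{Gri00}}] \label{conj:Gri}
A del Pezzo fibration of degree $1$, $2$ or $3$ is birationally rigid if and only if it satisfies the $K$-condition.
\end{Conj}

For nonsingular $X$, Pukhlikov \cite{Puk} proved rigidity under the stronger $K^2$-condition, assuming generality in degree $3$.
Grinenko \cite{Gri00,Gri03} proved the conjecture for nonsingular $X$ in degree $1$ and, assuming generality, in degree $2$.
He also treated the ``only if'' part in \cite{Gri99}.
For degree $3$ see further \cite{Sob,BCZ}.
Abban \cite{Abb} found a singular counterexample of degree $2$, and the conjecture has since been posed for semistable models \cite[Conjecture 6.7]{AFK}.
Singularities were thus regarded as the obstacle.
For example, Okada \cite{Oka} turned to reduction modulo $2$ for the fibrations $a(s,t) y^2 + f_4 = 0$ with an action of the Klein simple group because they are singular (see also \cite{Kry}).

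We show that the conjecture fails for nonsingular $X$, already for a cubic analogue of Okada's varieties.
Let $\mcB$ be the family of nonsingular hypersurfaces
\begin{equation} \label{eq:B}
\Phi = f(y) + w\, q(y;s,t) + w^2 l(y;s,t) + w^3 c(s,t) = 0
\end{equation}
in the $\mbP^3$-bundle over $\mbP^1_{s,t}$ whose Cox ring is graded by
\[
\begin{pmatrix}
s & t & y_0 & y_1 & y_2 & w \\
1 & 1 & 0 & 0 & 0 & -2 \\
0 & 0 & 1 & 1 & 1 & 1
\end{pmatrix}.
\]
Here $f,q,l,c$ have degrees $3,2,1,0$ in $y$ and $0,2,4,6$ in $s,t$.
The divisor $D = (w=0)$ is the product of $\mbP^1$ and the plane cubic $(f=0)$.
An {\it Eckardt point} of $X$ is a nonsingular point of a fiber whose tangent plane section consists of three distinct lines through it.

\begin{Thm} \label{thm:counter}
Every $X \in \mcB$ is a del Pezzo fibration of degree $3$ satisfying the $K$-condition.
If $D$ contains an Eckardt point, then $X$ is birational to a del Pezzo fibration of degree $1$.
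This applies, for instance, to
\[
y_0^3 + y_1^3 + y_2^3 + (s^6 + t^6) w^3 = 0 .
\]
\end{Thm}

Our main theorem gives the correct criterion.
We call a del Pezzo fibration of degree $3$ {\it Lefschetz} if $X$ is nonsingular and each fiber is a cubic surface that is nonsingular or has a single node.
This is essentially the generality condition of \cite{Puk}.

Let $p$ be an Eckardt point of $X \in \mcB$, say in the fiber $F = (t=0)$.
Near $F$ there is a relative hyperplane section $T_p$ with a triple point at $p$, and it is unique modulo $t^2$.
If $p \notin D$, then $T_p \cap D \cap F$ consists of three points.
Let $\nu(p)$ be the number of them at which the ruling of $D$ is tangent to $T_p$.
A fibration is {\it exceptional} if it belongs to $\mcB$ and has an Eckardt point $p$ with $p \in D$ or $\nu(p) = 1$.

\begin{Thm} \label{thm:main}
A Lefschetz del Pezzo fibration of degree $3$ is birationally rigid if and only if it satisfies the $K$-condition and is not exceptional.
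\end{Thm}

\begin{Cor} \label{cor:family}
A general member of $\mcB$ is birationally rigid, while some Lefschetz members are birational to del Pezzo fibrations of degree $1$.
Birational rigidity is neither open nor closed in $\mcB$.
\end{Cor}

Cubic surfaces with a node are GIT stable, so Lefschetz fibrations are semistable in the sense of Koll\'ar \cite{Kol97}.
Hence Conjecture \ref{conj:Gri} fails for semistable models too.
The members of $\mcB$ are all diffeomorphic, so the corollary also disproves the conjecture of Brown, Corti and Zucconi \cite[Section 2]{BCZ} that rigidity is a topological property.
Both conclusions remain valid for the weaker notion of rigidity in \cite{BCZ}, which allows composition with a birational self-map.
Failure of openness was found earlier for singular $3$-folds by Cheltsov and Grinenko \cite{CG}.
We do not classify fibrations with fibers worse than Lefschetz.

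The paper is organized as follows.
Theorem \ref{thm:counter} is proved in Section \ref{sec:const}, which can be read on its own.
In Section \ref{sec:models} we find all del Pezzo fibrations having the same generic fiber as a Lefschetz one.
They arise from three elementary transformations.
The simplest is Corti's transformation at an Eckardt point \cite[Example 5.8]{Cor96}, and unstable models of this kind also appear in \cite{Kol97,BCZ,Abb}.
The use of Geiser involutions and of convexity in that section is modelled on \cite{CPW}.
In Section \ref{sec:proof} we decide which of these models violate the $K$-condition and deduce Theorem \ref{thm:main}.

\section{Construction of counterexamples} \label{sec:const}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
The cubic $(f=0)$ is nonsingular, since at a singular point the zeros of $q$ would give singular points of $X$.
Thus every fiber is irreducible, and the hypersurface $(\Phi|_{w=1} = 0) \subset \mathbb{A}^5$ has an isolated singularity.
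Its graded coordinate ring is factorial by Grothendieck's theorem \cite[XI]{SGA2}.
Its slice
\[
U = (w = t = 1) \cong X \setminus (D \cup (t=0))
\]
therefore has trivial Picard group.
So $\Pic X$ is generated by $D$ and $F$.
By adjunction $y_i \in H^0(X,H)$, and $X$ is a del Pezzo fibration of degree $3$.
The rulings of $D$ have degree $0$ on $H$ and degree $1$ on $F$.
Hence $D$ is a fixed component of every system of class $H - \varepsilon F$, and the $K$-condition holds.

Suppose that $(t = w = y_0 = y_1 = 0)$ is an Eckardt point.
The coefficient of $y_2^2$ in $\Phi$ is a section of $H$ which is nonzero on $D$, and we take it as the coordinate $y_0$.
Then
\[
\Phi = y_0 y_2^2 + y_2 (y_0 B_1 + t B_2) + C,
\]
where $B_1,B_2,C$ do not involve $y_2$, and $C|_{y_0=t=0} = g(y_1,s^2 w)$ for a squarefree cubic form $g$.
This form contains $y_1^3$ because $f$ is irreducible.

Set $w = 1$, $y_0 = \lambda t^2$ and $y_2 = v/t$.
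We obtain a sextic surface
\[
S_\lambda = (\lambda v^2 + v (\lambda t B_1 + B_2) + C = 0) \subset \mbP(1_s,1_t,2_{y_1},3_v)
\]
over $\mbC(\lambda)$.
Its open subset $(t \ne 0)$ is the generic fiber of $y_0 \colon U \to \mathbb{A}^1$, so it is nonsingular and has trivial Picard group.
After completing the square, the curve $(t=0)$ becomes $\lambda v^2 + g - B_2^2/(4\lambda) = 0$, where $B_2$ is now independent of $\lambda$.
This is a nonsingular elliptic curve, as we see by letting $\lambda \to \infty$.
Hence $S_\lambda$ is a nonsingular del Pezzo surface of degree $1$ with $\Pic S_\lambda = \mbZ$.
The minimal model program over the $\lambda$-line produces a del Pezzo fibration with generic fiber $S_\lambda$, and it is birational to $X$.

In the last example, $y = (1:-1:0)$, $w = t = 0$ is an Eckardt point.
\end{proof}

\section{Models of a cubic surface} \label{sec:models}

The aim of this section is the following result.
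Elementary transformations are defined in Section \ref{sec:elem}.

\begin{Thm} \label{thm:models}
Let $X/\mbP^1$ be Lefschetz.
Every del Pezzo fibration with the same generic fiber is obtained from $X$ by chains of elementary transformations in finitely many fibers.
\end{Thm}

\subsection{Preliminaries}

Let $R$ be the henselian local ring of a nonsingular curve, with parameter $t$, and let $S$ be a nonsingular cubic surface over its fraction field.
We consider normal projective models of $S$ over $R$, and vertical divisors over them.
We freely use the minimal model program \cite{BCHM}, as well as multiplier ideals, Nadel vanishing and the restriction theorem \cite[Chapter 9]{Laz}.

A {\it terminal model} has terminal singularities, ample anticanonical class and an irreducible special fiber $mE$.
It is determined by the valuation $E$.
A {\it cubic model} is a hypersurface in $\mbP^3_R$ whose special fiber has Du Val singularities.
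Its singular points are isolated compound Du Val points, so it is a terminal model.

Given a terminal model $Y$, let $\mcM = \frac{1}{n} |{-n K_Y}|$ with $n \gg 0$.
We use the same letter for a general member and for proper transforms.
The discrepancy $a(G) := a(G;Y)$ is positive for all $G \ne E$.
For a cubic model $W$ with special fiber $F$ we have
\begin{equation} \label{eq:crep}
a(G) = a(G;W,\mcM) + a(F) \ord_G t .
\end{equation}
In particular $a(E;W,\mcM) < 0$ unless $Y = W$.

A nonsingular point $p \in F$ is {\it parabolic} if its tangent section $T_0$ is a cuspidal cubic, a conic with a tangent line, or three distinct concurrent lines.
Then $T_0$ is singular only at $p$, so it avoids the singular points of $F$.

\begin{Lem} \label{lem:curves}
Let $W$ be a cubic model and $\Delta \equiv -K_F$ an effective $\mbQ$-divisor on $F$.
\begin{enumerate}
\item The components of the tangent section at a parabolic point have coefficient at most $1$ in $\Delta$.
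\item Suppose that $F$ is nonsingular or has a single node.
Then all plane sections of $F$ are reduced.
At most one curve has coefficient greater than $1$ in $\Delta$.
Such a curve is a line $L$ through the node, and its coefficient is less than $2$.
\item If in addition $W$ is regular, then $\mult_C \mcM \le 1$ for every curve $C \subset F$.
A line through the node has conormal bundle $\mcO \oplus \mcO(1)$ in $W$.
\end{enumerate}
\end{Lem}

\begin{proof}
Only lines and conics can have coefficient greater than $1$.
For a line in the nonsingular locus, intersecting with the residual conics bounds the coefficient by $1$.
For a conic whose residual line has $L^2 < 0$, the nef class $-K_F - L/L^2$ gives the same bound.
This proves (1).

A cubic $z q + y^2 l$ is singular along $(z=y=q=0)$, which consists of two points, of one point that is not a node, or of a line.
So the plane sections in (2) are reduced.
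Distinct lines $L_1,L_2$ through the node have $L_i^2 = -1/2$ and $L_1 L_2 = 1/2$.
The conics residual to $L_1$ give $3c_1 + c_2 \le 4$ for their coefficients, which proves (2).

In (3) we need only consider a line $L$ through the node.
A general residual conic meets $L$ in two distinct points, so $\mult_L \mcM \le 1$.
The conormal bundle is the cokernel of a map $\mcO(-3) \to \mcO(-1)^2 \oplus \mcO$.
Its two quadratic entries are linearly independent, because plane sections are reduced.
Hence this bundle, which has degree $1$, has no quotient of negative degree.
\end{proof}

\subsection{Elementary transformations} \label{sec:elem}

Let $W$ be a cubic model with coordinates $x,y,z,u$ and equation
\[
\Phi = z (u^2 + \cdots) - g(x,y,u),
\]
and let $p = (0:0:0:1)$.
Give $x,y,t$ the weights $\alpha,\beta,1$ and put $d = \alpha + \beta + 1$.
Suppose that $g(x,y,1)$ has weighted order $d$, and that the part $g_0$ of its initial form not involving $t$ is, up to scalars, as follows:
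\[
\begin{array}{c|ccc}
(\alpha,\beta) & (1,1) & (1,2) & (2,3) \\ \hline
g_0 & \text{a squarefree cubic form} & y^2 + x^2 y & y^2 + x^3 .
\end{array}
\]
The {\it elementary transformation} at the parabolic point $p$ replaces $W$ by
\[
W^+ = (t^{-d} \Phi(t^\alpha x, t^\beta y, t^d z, u) = 0).
\]
The first column is the {\it Eckardt transformation}.
It exists and is unique at every Eckardt point.

The special fiber $G$ of $W^+$ is $z u^2 = \bar g(x,y,u)$, where $\bar g(x,y,1)$ is $g_0$ plus terms of lower weighted degree.
As a valuation, $G$ is monomial in $x,y,t$ with weights $\alpha,\beta,1$, and $a(G;W) = \alpha + \beta$.
The map $W^+ \ratmap W$ is a morphism on the {\it affine part} $(u \ne 0)$.
Since $g_0$ is squarefree, the tangent sections at points of the affine part are reduced.
The only singular point of $G$ is $q = (0:0:1:0)$, where the equation of $W^+$ lies in $u^2 + \mfm_q^3$.
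In particular $W^+$ is a cubic model.
By adjunction, $H^0(W^+,-K_{W^+})$ has the basis
\begin{equation} \label{eq:lattice}
t^\beta x, \quad t^\alpha y, \quad t^{-1} z, \quad t^{\alpha+\beta} u .
\end{equation}
A {\it chain} is a sequence of elementary transformations, each of which after the first is centered in the affine part created by the preceding one.

Near $p$ we also write $W$ as a graph $z = \psi(x,y,t)$.
The series $\psi$ has the same initial form as $g$.

\begin{Lem} \label{lem:tangent}
Let $P$ be a section of $W$ through $p$ whose transform on $W^+$ avoids the affine part of $G$.
Then the tangent plane of $S$ at $P$ specializes on $W^+$ to $(u=0)$.
\end{Lem}

\begin{proof}
Put $r = \min \{ \ord x(P)/\alpha, \ord y(P)/\beta \}$, so that $0 < r < 1$.
Up to signs, the tangent plane has the coefficients
\[
t^\alpha \psi_x(P), \quad t^\beta \psi_y(P), \quad t^d, \quad (x \psi_x + y \psi_y - \psi)(P)
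\]
on $W^+$.
The first three have order greater than $rd$.
The minimum $r$ is attained by exactly one of $x,y$, and $g_0$ contains a pure power of that variable.
So the last coefficient has order exactly $rd$.
\end{proof}

\begin{Lem} \label{lem:chain}
Let $W$ be a cubic model and $Y \subset \mbP^3_R$ a terminal model with reduced fiber $E$.
Suppose that the center of $E$ on $W$ is a nonsingular point of $F$ with reduced tangent section.
Then $Y$ is obtained from $W$ by a chain.
\end{Lem}

\begin{proof}
Choose coordinates on $W$ such that $z/t^{w_0}, y/t^{w_1}, x/t^{w_2}, u$ are coordinates on $Y$, with $w_0 \ge w_1 \ge w_2 \ge 1$.
Let $\mu$ be the order of $\Phi$ for these weights, where $t$ has weight $1$.
We may take
\begin{equation} \label{eq:M}
\mcM = \langle z,\ t^{w_0-w_1} y,\ t^{w_0-w_2} x,\ t^{w_0} u \rangle .
\end{equation}
Adjunction gives $a(E;W) = w_0 + w_1 + w_2 - \mu$, so $a(F) = \mu - w_1 - w_2 > 0$ by \eqref{eq:crep}.
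Thus every monomial $t^l x^i y^j$ of $g = -\Phi|_{z=0,u=1}$ satisfies
\begin{equation} \label{eq:mon}
l + i w_2 + j w_1 > w_1 + w_2 .
\end{equation}
In particular $(z=0)$ is the tangent plane, $z u^2$ has a unit coefficient, and $w_0 \ge \mu$.

If $y^2$ does not occur in $g \bmod t$, put $(\alpha,\beta) = (1,1)$.
If $y^2$ occurs and $x^3$ does not, then $w_1 > w_2$, and $x^2 y$ occurs by reducedness; put $(\alpha,\beta) = (1,2)$.
If both occur, then $w_2 < w_1 < 2 w_2$; put $(\alpha,\beta) = (2,3)$.
In each case $w_2 \ge \alpha$ and $w_1 \ge \beta$, and \eqref{eq:mon} shows that $g$ has $(\alpha,\beta,1)$-order $d$.
So we have an elementary transformation $W^+$, with fiber $G$, and the center of $E$ meets its affine part.

By \eqref{eq:M} we have $\ord_G \mcM = d$, hence $a(G) = a(F) - 1$.
If $G \ne E$, then $a(G) > 0$, and \eqref{eq:mon} holds on $W^+$ for the weights $w_1 - \beta$ and $w_2 - \alpha$.
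Both are positive because $\bar g$ is reduced.
So the center of $E$ is a point of the affine part, and we conclude by induction on $a(F)$.
\end{proof}

\subsection{Reduced fibers}

Let $Y$ be a terminal model with reduced fiber $E$.
Let $\bar Y \subset \mbP^3_R$ be the closure of the image of $S$ under a basis of $H^0(Y,-K_Y)$.
A section vanishing on $E$ is divisible by $t$, so the center of $E$ on $\bar Y$ is not contained in a plane.

\begin{Lem} \label{lem:image}
Either $Y = \bar Y$, or the special fiber of $\bar Y$ is the union of a plane $\Pi$ and an irreducible quadric $Q$ that realizes the valuation $E$.
In both cases $\bar Y$ has canonical singularities.
\end{Lem}

\begin{proof}
Suppose that the center of $E$ is a curve $C$.
It is not planar, so $\deg C \ge 3$ and the special fiber is nonsingular at its generic point.
The component $G$ of the fiber containing $C$ has $a(G) > 0$.
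As in \eqref{eq:crep}, the pair $(\bar Y,\mcM)$ is not canonical along $C$, so $\mult_C \mcM > 1$.
This is impossible, since $\mcM$ cuts out a cycle of degree $3$ on the special fiber.

So $E$ is a cubic or quadric component of the fiber, and $\bar Y$ is normal.
In the cubic case $Y$ and $\bar Y$ are isomorphic in codimension $1$ and have ample anticanonical classes, so they coincide.

In the quadric case we first check that $\bar Y$ is Du Val in codimension $2$.
This is clear along reduced components of $Q \cap \Pi$.
Along a double line, the transversal singularity has the form $\eta^2 = \xi^4 + t \varphi(\xi,t)$.
It is Du Val unless the right side has multiplicity $4$.
In that case blow up the line with weights $1,1,2$ for $\xi,t,\eta$.
The exceptional divisors $G_i$ have discrepancy $-1$, so on the blow-up
\[
\mcM \equiv -K_{\bar Y} + a(\Pi) \Pi + \sum (a(G_i) + 1) G_i .
\]
The transform $\gamma$ of a general conic on $Q$ avoids $\Pi$ and meets one $G_i$ transversally.
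Hence $\mcM \cdot \gamma = 3 + a(G_i) > 3$.
But $\gamma$ is a fiber component of a general hyperplane section, on which $\mcM$ is horizontal of degree $3$.
This is a contradiction.

Now let $\rho \colon Z \to \bar Y$ be a resolution.
The sheaf $\omega_{\bar Y}/\rho_* \omega_Z$ has finite support, and $H^0(\omega_{\bar Y}) = 0$.
The module $H^1(\rho_* \omega_Z) = H^1(\omega_Z)$ is torsion free over $R$ by \cite{Kol86} and is zero generically, so it vanishes.
Therefore $\rho_* \omega_Z = \omega_{\bar Y}$, and $\bar Y$ is canonical.
\end{proof}

\begin{Lem} \label{lem:geiser}
In the quadric case, $\Pi$ is the special fiber of a terminal model $Y'$.
The discriminant of $\bar Y'$ has smaller order than that of $\bar Y$, and $E$ is centered at a singular point of $\bar Y'$.
If $P$ is a section through a general point of $Q$, the specialization on $\bar Y'$ of the tangent plane at $P$ varies with that point.
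\end{Lem}

\begin{proof}
Let $\hat Y$ be the blow-up of $Y$ along $P$.
The sections of $-K_Y$ vanishing on $P$ give a subsystem of $|{-K_{\hat Y}}|$.
Its base locus is that of $|{-K_Y}|$, which is disjoint from $P$.
So $-K_{\hat Y}$ is nef and big, and $(\hat Y,\mcN)$ is a terminal pair for a general $\mcN \sim_{\mbQ} -K_{\hat Y}$.

The generic fiber of $\hat Y$ is a del Pezzo surface of degree $2$.
Let $e$ be its exceptional curve and $\sigma$ its Geiser involution.
The ample model of $-K_{\hat Y} + \overline{\sigma(e)}$ contracts exactly the divisor $\overline{\sigma(e)}$, and it is crepant for $\mcN$.
That divisor has discrepancy $1$ over the ample model, and all other exceptional divisors have positive discrepancy already for the pair.
So the ample model is terminal, with ample anticanonical class.
Identifying its generic fiber with $S$ by $\sigma$, we obtain a terminal model $Y'$ with fiber $\sigma(E)$.
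The projection from $P$ has degree $2$ and maps both $Q$ and $\Pi$ birationally onto the special fiber of $\mbP^2_R$.
Hence $\sigma(E) = \Pi$.

Write the equation of $\bar Y$ as $x_3 Q(x_0,\dots,x_3) + t^k C(x_0,x_1,x_2)$, choosing the equation $x_3$ of $\Pi$ so that $k$ is maximal.
Then $Q|_{x_3=0}$ does not divide $C$ modulo $t$.
So $x_0,x_1,x_2$ and $x_3' = x_3/t^k$ have linearly independent residues on $\Pi$, and
\[
\bar Y' = (x_3' Q(x_0,x_1,x_2,t^k x_3') + C = 0).
\]
The order of the discriminant has dropped by $8k$, and $E$ is centered at the singular point $(0:0:0:1)$.
The specialized tangent plane is defined by setting $x_3 = 0$ in the equation of the tangent plane of $Q$.
It varies because $Q$ is irreducible.
\end{proof}

\begin{Prop} \label{prop:reduced}
Let $W$ be a cubic model and $Y \ne W$ a terminal model with reduced fiber $E$.
Assume one of the following.
\begin{enumerate}
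\item[(a)] $W$ is regular, and $F$ is nonsingular or has a single node.
\item[(b)] The center of $E$ on $W$ is a parabolic point $p$.
\end{enumerate}
Then $Y$ is obtained from $W$ by a chain.
\end{Prop}

\begin{proof}
In case (a) the center of $E$ is a point, by Lemma \ref{lem:curves}(3).
It is a nonsingular point of $F$ because $\ord_E t = 1$.
If $Y = \bar Y$, then Lemma \ref{lem:chain} applies in both cases.
We exclude the quadric case by induction on the order of the discriminant of $\bar Y$.

Let $T$ be a general hyperplane section of $\bar Y$.
By Lemma \ref{lem:image}, every cubic model $W_1$, with fiber $F_1$, satisfies
\[
a(E;W_1,T) = a(\Pi;W_1,T) = - a(F_1;\bar Y) \le 0 .
\]
We deduce the following.
\begin{itemize}
\item[$(*)$] If one of $E,\Pi$ is centered at a parabolic point $p_1 \in F_1$, then the other is $F_1$ or is centered at $p_1$.
\end{itemize}
Indeed, $T \cap F_1$ must be singular at $p_1$, so it is the tangent section, and $T$ is nonsingular away from $p_1$.
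As $W_1$ is terminal, the only other possible centers are the components of $T \cap F_1$.
These are excluded by \eqref{eq:crep} and Lemma \ref{lem:curves}(1), since $E$ and $\Pi$ are fibers of terminal models.

By $(*)$ with $W_1 = W$, either $Y' = W$ or $Y'$ satisfies the hypothesis of the proposition.
The first is impossible, since $E$ is centered at a singular point of $\bar Y'$ and at a nonsingular point of $W$.
By induction, $Y' = \bar Y'$ is obtained by a chain, so $E$ is centered at its singular point $q$.
Let the last transformation of the chain start from $W_1$ at $p_1$.
We have $E \ne F_1$ because $Y \ne \bar Y$, so $E$ is centered at $p_1$ by $(*)$.
A section through a general point of $E$ thus passes through $p_1$ on $W_1$ and through $q$ on $Y'$.
By Lemma \ref{lem:tangent} its tangent plane specializes to a fixed plane.
This contradicts Lemma \ref{lem:geiser}.
\end{proof}

\subsection{Multiple fibers}

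Let $X$ be Lefschetz, and let $Y$ be a del Pezzo fibration with the same generic fiber.
By Proposition \ref{prop:reduced}(a), Theorem \ref{thm:models} follows once we show that $Y$ has no fiber $mE$ with $m \ge 2$.
Suppose that it has one over $t = 0$.
We may assume that $Y$ and $X$ agree over all other points.

\begin{Lem} \label{lem:center}
The center of $E$ on $X$ is a parabolic point.
\end{Lem}

\begin{proof}
The first Sarkisov link in the factorization of $X \ratmap Y$ extracts a divisor $E'$ with $a(E';X,\mcM) < 0$.
It ends with a del Pezzo fibration whose special fiber is $m'E'$ \cite{Cor95}.
By Lemma \ref{lem:curves}(3) the center of $E'$ is a point $p$.
By Kawakita's theorem \cite{Kaw}, the extraction is a weighted blow-up with weights $(1,a,b)$.
Hence $\ord_{E'} \mfm_p = 1$.

Work over $R$ and let $\mcJ = \mcJ(X,(1-\eta)(\mcM + F))$ for a small $\eta > 0$.
By Nadel vanishing, $R \to H^0(\mcO_X/\mcJ)$ is surjective.
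So the reduced cosupport $Z$ of $\mcJ$ is connected, and it contains the centers of $E$ and $E'$.
By Lemma \ref{lem:curves}(2) and the restriction theorem, $Z$ is either $p$ or a line $L$ through the node.
In the latter case $\mcJ = \mcI_L$ at the generic point of $L$, where $t \in \mcJ$ because $\mult_L \mcM \le 1$.
In both cases $\mcI_Z/\mcJ$ has finite support, and the surjectivity gives $\mcI_Z = \mcJ + (t)$.
Since $a(E';X,\mcM) < 0$, we have $\ord_{E'} \mcJ \ge m'$.
Therefore $\ord_{E'} \mcI_Z \ge m'$.

Suppose that $m' \ge 2$.
Then $Z = L$.
Let $\Sigma \supset L$ be a general nonsingular surface germ at $p$, and write $\mcM|_\Sigma = cL + \mcM'$ with $c = \mult_L \mcM \le 1$.
As the conormal bundle is $\mcO \oplus \mcO(1)$, the coefficients of the leading form of $\mcM$ along $L$ have degree at most $1 + c$.
Hence $(\mcM' \cdot L)_p \le 2$.
Restricting first to $\Sigma$ and then to $L$, we see that
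\[
\mcJ' = \mcJ(X,(1-\eta)(\mcM + \Sigma))
\]
contains a function whose restriction to $L$ vanishes to order at most $1$ at $p$.
But $\ord_{E'} \mcJ' \ge \ord_{E'} \Sigma \ge 2$.
Together with $\ord_{E'} \mcI_L \ge 2$, this contradicts $\ord_{E'} \mfm_p = 1$.

So $m' = 1$, and $p$ is parabolic by Proposition \ref{prop:reduced}(a).
Its tangent section avoids the node, so $p$ lies on no line through the node.
Hence $Z = p$.
\end{proof}

Make the base change $t = \tau^m$, and let $\tilde X$ and $\tilde Y$ be the normalized pullbacks.
Then $\tilde X$ is a cubic model.
The map $\tilde Y \to Y$ is \'etale in codimension $1$, so $\tilde Y$ is terminal.
Its special fiber is reduced, with Galois conjugate components $E_i$.

Each $E_i$ is the fiber of a terminal model $Y_i$.
To construct it, contract the other components by a minimal model program on a $\mbQ$-factorialization and pass to the anticanonical model.
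This is crepant for $\mcM$.
Moreover $a(E_j;Y_i) = \ord_{E_j} \mcM > 0$ for $j \ne i$, since $\mcM$ does not contract $E_j$.
By Lemma \ref{lem:center} and Proposition \ref{prop:reduced}(b), each $Y_i$ is obtained from $\tilde X$ by a chain.

\begin{Lem} \label{lem:irred}
The special fiber of $\tilde Y$ is irreducible.
\end{Lem}

\begin{proof}
Suppose that $E_2 \ne E_1$.
Let the last transformation leading to $Y_1$ start from a model $W$, with fiber $F$, at a point $p$.
We use the notation of Section \ref{sec:elem} with $\tau$ in place of $t$, and compute $a(\,\cdot\,)$ on $\tilde Y$.
Since $a(F;\tilde X) < a(E_i;\tilde X)$, the divisor $F$ is none of the $E_i$.
So $a(F) > 0$, and $a(E_i;W,\mcM) < 0$ for all $i$.

Let $T_0$ be the tangent section at $p$, and write $\Delta = \mcM|_F = c T_0 + (1-c) \Delta'$, where $\Delta'$ omits a component of $T_0$.
Let $\omega$ be the monomial valuation on $F$ with weights $\alpha,\beta$.
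Each component of $T_0$ has degree at most $\beta$, and $x,y$ vanish along it to orders at least $\alpha,\beta$.
Hence $\omega(\Delta') \le \beta$.
From $\omega(\Delta) > \alpha + \beta$ and $\omega(T_0) = d$ we get $1 - c < 1/(\alpha+1)$.
So a curve through $p$ which is not in $T_0$ has coefficient less than $\beta/(\alpha(\alpha+1)) \le 1$ in $\Delta$.
With Lemma \ref{lem:curves}(1), this shows that $p$ is isolated in the non-klt locus of $(W,(1-\eta)(\mcM+F))$.
That locus is connected, so $E_2$ is centered at $p$.
We also record that $\mult_p \Delta \le 2$ unless $(\alpha,\beta) = (1,1)$.

By Proposition \ref{prop:reduced}(b), $Y_2$ is obtained from $W$ by a chain.
The $E_i$ have equal discrepancies over $\tilde X$, hence over $W$, so this chain has length $1$.
The Eckardt transformation is unique, so $(\alpha,\beta) \ne (1,1)$.
For some section $P$ through $p$, the valuation $E_2$ is monomial with weights $\alpha,\beta,1$ in $x - x(P)$, $y - y(P)$ and $\tau$.
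The weighted order condition at $P$ gives $\psi_{xx}(P) \in (\tau^2)$.
If $(\alpha,\beta) = (1,2)$, this says that $y(P) \in (\tau^2)$, and so $E_2 = E_1$.

Let $(\alpha,\beta) = (2,3)$.
After adding a multiple of $y$ to $x$, we may assume that $x^2 y$ does not occur in $\psi \bmod \tau$.
Then $x(P) \in (\tau^2)$, and so $j = \ord y(P)$ is $1$ or $2$.
Let $G$ be the monomial valuation with weights $j,j,1$.
The initial form of $\mcM$ at $G$ defines a $\mbQ$-divisor of degree at most $\mult_p \Delta \le 2$ on the plane with coordinates $\xi = x/\tau^j$ and $\zeta = y/\tau^j$.
Since $a(G) > 0 = a(E_1)$, each monomial $\xi^k \zeta^l$ of this form, with exponents normalized as for $\mcM$, satisfies
\[
(2-j) k + (3-j) l > 5 - 2j .
\]
As $k + l \le 2$, we get $l > 1$.
So the line $(\zeta = 0)$ has coefficient greater than $1$.
Applying this to $E_2$ gives a second, parallel, line with coefficient greater than $1$.
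This contradicts the degree bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
We now know that $\tilde Y = Y_1$ is a cubic model.
Diagonalizing the valuation $\frac{1}{m} \ord_E$ on $H^0(X,-K_X)$, we get coordinates on $X$ as in the proof of Lemma \ref{lem:chain}, with weights $w_i \in \frac{1}{m} \mbZ$.
The fiber of $\tilde Y$ is not a cone, so $\mu = w_0$, and $E$ is monomial in $x,y,t$.
Thus $a(E;X)/m = w_1 + w_2 + 1 - 1/m$, and $\mcM$ is given by \eqref{eq:M} with fractional exponents.

Let $G$ be the monomial valuation with integer weights $w_1',w_2',1$ for $y,x,t$, and put $\delta = \mu - \ord_G \mcM$.
We have $G \ne E$ because $m \ge 2$.
By \eqref{eq:crep}, the inequality $a(G) > 0$ gives
\begin{equation} \label{eq:round}
(w_1' - w_1) + (w_2' - w_2) + \delta \ge 1,
\end{equation}
since the left side lies in $\frac{1}{m} \mbZ$ and exceeds $1 - 1/m$.
As $z$ is a unit multiple of the cubic polynomial $g$, we have $\delta \le 3 \max \{0, w_1 - w_1', w_2 - w_2'\}$.

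Let $f \ge f'$ be the fractional parts of the two weights.
Rounding both weights up in \eqref{eq:round} gives $f' > 0$ and $f + f' \le 1$.
Rounding both down gives $2f \ge 1 + f'$.
Rounding only the one with fractional part $f'$ down gives $2f' \ge f$.
Hence equality holds throughout, and $(f,f') = (2/3,1/3)$.
Equality in the bounds for $\delta$ means that $g$ contains monomials $t^l x^3$ and $t^{l'} y^3$ of weight exactly $\mu$.
In particular $\mu \ge 3 w_1$.
On the other hand, $g \bmod t$ is reduced, so it contains $x^3$ or $x^2 y$, and $\mu \le w_1 + 2 w_2$.
Thus $w_1 = w_2$, which contradicts $f \ne f'$.
\end{proof}

\section{Proof of Main Theorem} \label{sec:proof}

Throughout this section $X$ is Lefschetz, and $S$ is its generic fiber.
Since $\Pic S = \mbZ K_S$, the surface $S$ contains no line defined over $\mbC(\mbP^1)$, and its hyperplane sections are prime divisors.

Moreover, $S$ has no rational Eckardt point.
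Indeed, the corresponding section would meet each fiber at a nonsingular point.
The tangent sections there are reduced, so the three lines would define an \'etale cover of $\mbP^1$.
They would then be defined over $\mbC(\mbP^1)$.

\subsection{Models violating the $K$-condition}

Let $X'$ be any del Pezzo fibration with generic fiber $S$, and let $H = -K_{X'}$.
By Theorem \ref{thm:models}, $X'$ is a hypersurface in the projectivization of
\[
\pi_* \mcO(H) = \bigoplus \mcO(e_i), \qquad e_0 \ge e_1 \ge e_2 \ge e_3 ,
\]
with coordinates $x_i \in H^0(H - e_i F)$.
Set
\[
h = 8 - \sum e_i, \qquad k = -e_3, \qquad \delta = 2 - e_1 - e_2 - k .
\]
By adjunction $H^3 = 18 - 2h$, and the coefficient of $x_a x_b x_c$ has degree $e_a + e_b + e_c + h - 6$.
In particular that of $x_0 x_3^2$ has degree $\delta$.
Since $S$ is nonsingular and contains no line, we have
\begin{equation} \label{eq:basic}
\delta \ge 0, \qquad 3 e_2 \ge 6 - h .
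\end{equation}
The family $\mcB$ is the case $e = (2,0,0,0)$.
By \eqref{eq:lattice}, the three elementary transformations increase $h$ by $3$, $5$ and $9$ respectively.

Let $\Gamma$ be the section $(x_0 = x_1 = x_2 = 0)$, so that $H \cdot \Gamma = -k$.
At a singular point of $X'$ the equation lies in $u^2 + \mfm^3$.
So all its partial derivatives vanish to order at least $2$ along any section through that point.
Consequently,
\begin{equation} \label{eq:smooth}
\text{if $\Gamma \subset X'$ and $\delta \le 1$, then $X'$ is nonsingular along $\Gamma$.}
\end{equation}

\begin{Prop} \label{prop:K}
If $X'$ violates the $K$-condition, then one of the following holds.
\begin{enumerate}
\item[(a)] $e_1 \ge 1$ and $h \le 9$.
\item[(b)] $e_3 \ge 0$, and so $h \le 8$.
\item[(c)] $e = (0,0,0,-1)$ and $\Gamma \subset X'$.
\item[(d)] $e = (0,0,-1,-1)$ and $X' \ne X$.
\end{enumerate}
\end{Prop}

\begin{proof}
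If $e_1 \ge 1$, then \eqref{eq:basic} gives $e_2 \ge e_0 + 2 e_1 - 4 \ge -1$ and $e_3 \ge e_1 + e_2 - 2 \ge -2$.
Hence $h \le 9$.
From now on assume that $e_1 \le 0$ and $k \ge 1$.
Let $\mcM$ be mobile of class $H - \varepsilon F$, and let $D_0 = (x_0 = 0)$.
Intersecting the nef class $H + kF$ with $\mcM^2$ and with $\mcM \cdot D_0$, we get
\begin{equation} \label{eq:kappa}
18 - 2h + 3k = 6 + 2 e_0 - k - 2\delta > 3 \max \{e_0,0\} .
\end{equation}

Suppose that $e_2 = e_3$ or $\Gamma \not\subset X'$.
Then $3k \le h - 6$, and \eqref{eq:kappa} gives $k = 1$, $h \in \{9,10\}$ and $e_0 \le 0$.
So $e = (0,0,0,-1)$ or $(0,0,-1,-1)$.
In the first case $\Gamma \subset X'$, since otherwise $H$ would be nef with $H^3 = 0$.

Suppose next that $e_2 > e_3$ and $\Gamma \subset X'$.
If $k = 1$, then $e_1 = e_2 = 0$ and $\delta = 1$.
If $k \ge 2$, then \eqref{eq:kappa} gives $\delta \le 1$.
So $X'$ is nonsingular along $\Gamma$.
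Take $x_2$ general in $H^0(H - e_2 F)$ and write
\[
D_0 \cap (x_2 = 0) = j \Gamma + C .
\]
Here $j \le 2$ because $S$ has no rational Eckardt point, and $C$ moves in $D_0$.
The ideal of $\Gamma$ on $C$ is generated by $x_1$.
So $c = \mult_\Gamma \mcM$ satisfies
\[
H \cdot C > \mcM \cdot C \ge c\, (H - e_1 F) \cdot C .
\]
As $e_1 \le 0$, we conclude that $H \cdot C > 0$ and $c < 1$.

The conormal bundle of $\Gamma$ is $\mcO(a) \oplus \mcO(b)$ with $a \le b$ and $a + b = k + 2$.
It is a quotient of $\bigoplus_{i \le 2} \mcO(e_i + k)$, so $a \ge e_2 + k \ge 1$.
The leading form of $\mcM$ along $\Gamma$ is nonzero, so $cb \ge k + \varepsilon$.
Hence $b > k$ and $a = e_2 + k = 1$.
Then $e_1 = 1 - \delta$, which forces $e_1 = 0$ and $\delta = 1$.

The coefficients of $x_0 x_3^2$, $x_1 x_3^2$ and $x_2 x_3^2$ have degrees $1$, $1 - e_0$ and $2 - k - e_0$, and they have no common zero.
So $e_0 \le 1$.
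If $e_0 = 1$, then $j = 1$ and
\[
H \cdot C = H^3 - 3(e_0 + e_2) + k = 0,
\]
a contradiction.
Thus $e = (0,0,1-k,-k)$, and $k \le 3$ by \eqref{eq:kappa}.
The value $k = 1$ is case (c).

It remains to exclude $e = (0,0,1-k,-k)$ for $k = 2,3$, and $e = (0,0,-1,-1)$ for $X' = X$.
Let $T = (x_0 = 0)$ be a general member of the pencil $|H|$.
Setting $x_1 = 1$ identifies $T \setminus (x_1 = 0)$ with $\bar T \setminus \Lambda$, where $\bar T \subset \mbP(1,1,-e_2,-e_3)$ is a hypersurface in the coordinates $s,t,x_2,x_3$ and $\Lambda = (s = t = 0)$.
On this open set $\mcM$ is an effective divisor of class $-\varepsilon \mcO(1)$.
Therefore $\Lambda \subset \bar T$.
We will see that $\bar T$ is generically nonsingular along $\Lambda$.
It follows that $\Lambda$ is big on the normalization, so $\Lambda^2 > 0$.
To reach a contradiction it suffices to find a member $j \Lambda + C$ of $|\mcO(1)|$ with $C \cdot \Lambda \ge \mcO(1) \cdot \Lambda$.

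Let $k = 2$ or $3$.
The surface $\bar T$ has degree $2k+1$, and $x_2 x_3^2$ does not occur in its equation.
The coefficient of $x_3^2$ is a linear form that varies with $T$, and we call it $t$.
Thus $\bar T$ has a cyclic quotient singularity of index $k$ at $o = (0:0:0:1)$.
The coefficients of $x_2^3$ and $x_2^2 x_3$ have degree at most $2$ and do not depend on $T$.
They are not both zero, since $S$ contains no line.
So $(t=0) = j \Lambda + C$ with $j \le 2$.
The monomials free of $t$ and $x_2$ are divisible by $s^{k+1}$, so $C$ passes through $o$.
Hence
\[
C \cdot \Lambda \ge \frac{1}{k} \ge \frac{1}{k(k-1)} = \mcO(1) \cdot \Lambda .
\]

For $e = (0,0,-1,-1)$, the surface $\bar T$ is a quartic with equation $s A + t B$ modulo $(s,t)^2$.
Here $A,B$ are cubic forms in $x_2,x_3$, not both zero and independent of $T$.
If they are linearly independent, the curve residual to $\Lambda$ in a general plane meets $\Lambda$ at a nonsingular point of $\bar T$.
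Otherwise we may assume that $A = 0$.
Then $(t=0) = 2\Lambda + C$, where $C$ is the conic that $T$ cuts out, residually to the line $(x_0 = x_1 = 0)$, on the fiber of $X$ over $t = 0$.
Plane sections of that fiber are reduced, so a point of $C \cap \Lambda$ moves with $T$ and is not a zero of $B$.
In both cases $C \cdot \Lambda \ge 1$.
\end{proof}

\begin{Lem} \label{lem:nonrigid}
If $X'$ violates the $K$-condition and is as in {\rm (a)} or {\rm (b)}, or if $X'$ is as in {\rm (c)}, then $X$ is not birationally rigid.
\end{Lem}

\begin{proof}
In cases (a) and (b) there is a mobile $\mcN$ of class $H - \varepsilon F$ such that $(S,\mcN|_S)$ is canonical.
In case (a), take the pencil spanned by $s^{e_0-e_1} x_0$ and $x_1$.
In case (b), take a convex combination of the free system $|H|$ and $\mcM$, with a small weight on $\mcM$.

On a resolution that makes $\mcN$ free, $K + \mcN$ is not pseudoeffective, but it is effective on the generic fiber over $\mbP^1$.
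The $(K+\mcN)$-minimal model program ends with a Mori fiber space on whose fibers $K + \mcN$ is negative.
These fibers are not the transforms of the fibers of $\pi$.

In case (c), by \eqref{eq:smooth} we can write the equation of $X'$ as
\[
x_3^2 (s x_0 + t x_1) + x_3\, q(x;s,t) + c(x;s,t) = 0, \qquad x = (x_0,x_1,x_2) .
\]
The generic fiber of the projection to $\mbP^2_x$ is a nonsingular plane cubic in the coordinates $s,t,x_3$, with the point $O = (0:0:1)$.
The tangent line at $O$ meets it again at
\[
O' = (-x_1 q_* : x_0 q_* : -c_*),
\]
where $q_*,c_*$ are obtained from $q,c$ by putting $(s,t) = (-x_1,x_0)$.
The tangent section of $S$ at $\Gamma$ is prime and $\Gamma$ is not an Eckardt point.
So $q_*$ is a nonzero quartic, and it is coprime to $c_*$.

Along a component of $(q_* = 0)$, the point $O' \ne O$ specializes to $O$, at which the special curve is nonsingular.
In residue characteristic $0$ the kernel of reduction is torsion free.
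So $O'$ has infinite order in the group law with origin $O$.
The map $\pi$ restricts to the pencil $|O + O'|$, which is therefore not preserved by the inversion.
The inversion is thus a birational self-map of $X$ that does not preserve $\pi$.
\end{proof}

\subsection{The rigidity criterion}

\begin{Lem} \label{lem:low}
If $X$ satisfies the $K$-condition and $h(X) \le 7$, then $X \in \mcB$.
\end{Lem}

\begin{proof}
The $K$-condition implies that $e_1 \le 0$.
By \eqref{eq:basic} we get $e_1 = e_2 = 0$ and $h \in \{6,7\}$.
Suppose that $k \ge 1$.
Then $\Gamma \subset X$, and $x_1 x_3^2$ and $x_2 x_3^2$ do not occur in the equation.
Nonsingularity forces $\delta = 0$, that is, $k = 2$.
Then no $x_i x_j x_3$ with $i,j \in \{1,2\}$ occurs, and $\Gamma$ is an Eckardt point of $S$, which is impossible.

So $e = (2,0,0,0)$ or $(1,0,0,0)$.
In the latter case $H$ is free and big.
Every curve of $H$-degree $0$ lies in $D_0 \sim H - F$, and $H^2 \cdot D_0 = 1$.
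Hence $|H|$ contracts no divisor, and the $K$-condition fails.
\end{proof}

\begin{Lem} \label{lem:eck}
Let $X \in \mcB$, and let $X'$ be its Eckardt transformation at $p$.
Then $e_1(X') \ge 1$ if and only if $p \in D$.
For $p \notin D$, the model $X'$ is as in {\rm (c)} if and only if $\nu(p) = 1$.
\end{Lem}

\begin{proof}
We have $\sum e_i(X') = -1$.
By \eqref{eq:lattice}, $H^0(X',H-F)$ is the space of sections of $-K_X$ having multiplicity at least $3$ at $p$.
If $p \in D$, it contains $t^2 w$ and the section $y_0$ of Section \ref{sec:const}.
These define distinct prime divisors on $X'$, so $e_1(X') \ge 1$.

Let $p \notin D$.
A nonzero section $t w (as + bt)$ has multiplicity at most $2$ at $p$, so $h^0(X',H-F) \le 1$ and $e_1(X') \le 0$.
Write $T_p = (z=0)$ and $z|_D \equiv \ell_0(y) + t \ell_1(y) \bmod t^2$.
Then $\nu(p)$ counts the zeros of $\ell_1$ among the three points $(\ell_0 = f = 0)$.
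So $\nu(p) \in \{0,1,3\}$.
We have $h^0(X',H-F) = 1$ exactly when $\ell_1$ is a multiple of $\ell_0$, that is, when $\nu(p) = 3$.
Otherwise $e(X') = (0,0,0,-1)$.

It remains to decide when $X'$ contains a section of negative $H$-degree.
The transform of $D$ belongs to $|{-K_{X'}}|$, so such a section is a ruling of $D$.
By \eqref{eq:lattice}, a ruling has negative degree on $X'$ exactly when $z$ vanishes on it to order at least $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ violates the $K$-condition, it is not rigid by Proposition \ref{prop:K} and Lemma \ref{lem:nonrigid}.
If $X$ is exceptional, it is not rigid by Theorem \ref{thm:counter} when $p \in D$, and by Lemmas \ref{lem:eck} and \ref{lem:nonrigid} when $\nu(p) = 1$.

Conversely, suppose that $X$ satisfies the $K$-condition and is not rigid.
Factor a map to a Mori fiber space that does not preserve the fibers into Sarkisov links \cite{Cor95}.
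The minimal cubic surface $S$ is birationally rigid by the theorem of Segre, Manin and Iskovskikh \cite{Isk}.
So the first link that is not over $\mbP^1$ starts from a del Pezzo fibration $X'$ with generic fiber isomorphic to $S$.
This link is a two-ray game on $X'$ ending in a $K$-negative contraction, so $X'$ violates the $K$-condition.

In particular $X' \ne X$.
By Theorem \ref{thm:models} and Proposition \ref{prop:K},
\[
h(X) + 3 \le h(X') \le 10 .
\]
Lemma \ref{lem:low} shows that $X \in \mcB$, so $h(X) = 6$.
Hence $X'$ is a single Eckardt transformation of $X$, and $h(X') = 9$.
Thus $X'$ is in case (a) or (c), and $X$ is exceptional by Lemma \ref{lem:eck}.
\end{proof}

\subsection{Variation in the family $\mcB$}

\begin{proof}[Proof of Corollary \ref{cor:family}]
Fix a general $f$, and fix $\Phi \bmod t^2$ so that the fiber over $t = 0$ is nonsingular.
Let the remaining coefficients of \eqref{eq:B} vary.
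Over any other point of $\mbP^1$, the fiber ranges over all cubic surfaces with plane section $(f=0)$.
The first derivatives of $l$ and $c$ at that point vary freely and independently of the fiber.

Each of the following events at that point has codimension at least $2$:
\begin{itemize}
\item the fiber is singular and is not a cubic with a single node;
\item the total space is singular;
\item the fiber has an Eckardt point on $D$;
\item the fiber has an Eckardt point $p \notin D$ with $\nu(p) > 0$.
\end{itemize}
For the last event, having an Eckardt point is one condition.
Changing the derivatives of $l$ and $c$ then changes the form $\ell_1$ of Lemma \ref{lem:eck} arbitrarily, so $\nu(p) > 0$ is a second condition.
Therefore a general choice gives a Lefschetz $X$, and only the data at $t = 0$ can make it exceptional.

If the fiber over $t = 0$ is general, then $X$ is rigid by Theorem \ref{thm:main}.
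If it is $f + w^3$, then $D$ contains an Eckardt point, and Theorem \ref{thm:counter} applies.
So the rigid locus is dense and is not closed.

Finally take $\Phi \equiv f + w^2 (y_0 + t \ell_1(y)) \bmod t^2$ in the chart $s = 1$.
The fiber over $t = 0$ is a general cubic surface with an Eckardt point, so it has exactly one, namely $p = (y = 0) \notin D$.
For $\ell_1 = 0$ we have $\nu(p) = 3$, and $X$ is rigid.
Now choose an arbitrarily small $\ell_1$ vanishing at exactly one point of $(y_0 = f = 0)$, keeping the other coefficients fixed.
The resulting fibration is Lefschetz and has $\nu(p) = 1$, so it is not rigid.
Hence the rigid locus is not open.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Abb]{Abb} H.~Abban, Singular del Pezzo fibrations and birational rigidity, arXiv:1401.1642.

\bibitem[AFK]{AFK} H.~Abban, M.~Fedorchuk and I.~Krylov, Stability of fibrations over one-dimensional bases, arXiv:1912.08779.

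\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\bibitem[BCZ]{BCZ} G.~Brown, A.~Corti and F.~Zucconi, Birational geometry of 3-fold Mori fibre spaces, arXiv:math/0307301.

\bibitem[CG]{CG} I.~Cheltsov and M.~Grinenko, Birational rigidity is not an open property, Bull. Korean Math. Soc. {\bf 54} (2017), 1485--1526.

\bibitem[CPW]{CPW} I.~Cheltsov, J.~Park and J.~Won, Affine cones over smooth cubic surfaces, J. Eur. Math. Soc. {\bf 18} (2016), 1537--1564.

\bibitem[Cor95]{Cor95} A.~Corti, Factoring birational maps of threefolds after Sarkisov, J. Algebraic Geom. {\bf 4} (1995), 223--254.

\bibitem[Cor96]{Cor96} A.~Corti, Del Pezzo surfaces over Dedekind schemes, Ann. of Math. {\bf 144} (1996), 641--683.

\bibitem[Gri99]{Gri99} M.~Grinenko, On a rigidity criterion for del Pezzo fibrations over $\mbP^1$, arXiv:math/9911210.

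\bibitem[Gri00]{Gri00} M.~Grinenko, Birational properties of pencils of del Pezzo surfaces of degree 1 and 2, arXiv:math/0002252.

\bibitem[Gri03]{Gri03} M.~Grinenko, Birational properties of pencils of del Pezzo surfaces of degrees 1 and 2. II, Sb. Math. {\bf 194} (2003), 669--695.

\bibitem[Isk]{Isk} V.~A.~Iskovskikh, Factorization of birational maps of rational surfaces from the viewpoint of Mori theory, Russian Math. Surveys {\bf 51} (1996), 585--652.

\bibitem[Kaw]{Kaw} M.~Kawakita, Divisorial contractions in dimension three which contract divisors to smooth points, Invent. Math. {\bf 145} (2001), 105--119.

\bibitem[Kol86]{Kol86} J.~Koll\'ar, Higher direct images of dualizing sheaves I, Ann. of Math. {\bf 123} (1986), 11--42.

\bibitem[Kol97]{Kol97} J.~Koll\'ar, Polynomials with integral coefficients, equivalent to a given polynomial, Electron. Res. Announc. Amer. Math. Soc. {\bf 3} (1997), 17--27.

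\bibitem[Kry]{Kry} I.~Krylov, Birational geometry of del Pezzo fibrations with terminal quotient singularities, arXiv:1606.03252.

\bibitem[Laz]{Laz} R.~Lazarsfeld, Positivity in algebraic geometry II, Springer, 2004.

\bibitem[Oka]{Oka} T.~Okada, Nonrational del Pezzo fibrations admitting an action of the Klein simple group, arXiv preprint, 2015.

\bibitem[Puk]{Puk} A.~V.~Pukhlikov, Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces, Izv. Math. {\bf 62} (1998), 115--155.

\bibitem[SGA2]{SGA2} A.~Grothendieck, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux, North-Holland, 1968.

\bibitem[Sob]{Sob} I.~V.~Sobolev, Birational automorphisms of a class of varieties fibred into cubic surfaces, Izv. Math. {\bf 66} (2002), 201--222.

\end{thebibliography}

\end{document}
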